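\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\Vol}{\operatorname{Vol}}

\begin{document}

\title[Uniform $L^p$ inequality and the Hodge spectrum]{Uniform $L^p$ inequality for differential forms and the Hodge spectrum of a semialgebraic set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the number of small eigenvalues of the Hodge Laplacian on a semialgebraic submanifold of the unit ball is bounded in terms of the number and degrees of its defining polynomials and the ambient dimension. This holds for forms of every degree, with no hypothesis on the singularities. Weyl's law holds with a remainder that is uniform in the same sense, and that has the optimal order for complex projective varieties. These results follow from a Poincar\'e type $L^p$ inequality, $1<p<\infty$, valid with one constant over an entire subanalytic family, modulo a space of forms of bounded dimension.
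\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $M$ be a smooth semialgebraic submanifold of the unit ball of $\R^n$, of dimension $m\ge1$, with the induced metric. Nothing is assumed about its closure: $M$ may be the regular part of a singular variety, or a domain with cusps. If $M$ is described by at most $D$ polynomials of degree at most $D$, then its Betti numbers are bounded in terms of $n$ and $D$. Such bounds go back to Oleinik, Petrovskii, Thom and Milnor \cite{Mi}. For compact $M$ the Betti numbers count the zero eigenvalues of the Hodge Laplacian. We prove that $n$ and $D$ control the number of eigenvalues below any level.

By a {\bf subanalytic family} we mean a collection $\mathcal M$ of smooth $m$-dimensional submanifolds of the unit ball, all of which are fibers of one globally subanalytic set. The manifolds above, with $m,n,D$ fixed, form such a family. Let $\Delta_k$ be the Hodge Laplacian on $k$-forms with absolute boundary conditions (see Section \ref{s2}). Let $N_k(\lambda)$ be the rank of its spectral projection for $[0,\lambda]$, and put $c_{m,k}=\binom mk(2\pi)^{-m}\Vol(B^m)$, where $B^m$ is the unit ball.

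\begin{thm}\label{A}
For every subanalytic family $\mathcal M$ there is a constant $C$ such that, for all $M\in\mathcal M$, all $k$ and all $\lambda\ge0$,
\begin{equation}\label{count}
N_k(\lambda)\le C(1+\lambda)^{m/2}
\end{equation}
and
\begin{equation}\label{weyl}
\bigl|N_k(\lambda)-c_{m,k}\Vol(M)\lambda^{m/2}\bigr|\le C(1+\lambda)^{(m-1)/2}\log(2+\lambda).
\end{equation}
\end{thm}

\begin{thm}\label{B}
Let $M$ be the regular part of a variety in $\mathbb{CP}^N$ of pure real dimension $m>0$ and degree at most $D$, with the Fubini--Study metric. Then, for all $k$ and all $\lambda\geq 0$,
$$\bigl|N_k(\lambda)-c_{m,k}\Vol(M)\lambda^{m/2}\bigr|\le C(N,D)\,(1+\lambda)^{(m-1)/2}.$$
\end{thm}

The multiplicities of the eigenvalues of projective space show that the last exponent is optimal. The constants involve neither curvature nor injectivity radius, and both of these degenerate in algebraic families. So the theorems have content even for compact smooth $M$. They rest on the following inequality.

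\begin{thm}[Uniform $L^p$ inequality]\label{C}
For every subanalytic family $\mathcal M$ and every $1<p<\infty$ there is a constant $C$ with the following property. For all $M\in\mathcal M$ and all $k$ there is a space $F$ of closed $L^p$ $k$-forms on $M$, with $\dim F\le C$, such that every closed $L^p$ $k$-form $\omega$ can be written as
\begin{equation}\label{ineq}
\omega=f+d\xi,\qquad f\in F,\qquad \|f\|_{L^p}+\|\xi\|_{L^p}\le C\|\omega\|_{L^p}.
\end{equation}
\end{thm}

In particular the $L^p$ Betti numbers are bounded on $\mathcal M$. The space $F$ is needed even for exact $\omega$: when a conic degenerates to two lines, its first positive eigenvalue tends to zero. Our constants are not explicit, and we do not know whether the logarithm in \eqref{weyl} can be removed.

The starting point of this article is \cite{Sh}, where Shartser proves an $L^p$ Poincar\'e inequality for forms on one fixed semialgebraic set, for $p$ large in terms of that set. Valette \cite{V3,V4} obtained de Rham, duality and Hodge theorems on a fixed subanalytic manifold for $p$ large or close to $1$. These ranges need not contain $2$. For conical singularities and horns see \cite{Ch,Y}.

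For functions, Gromov \cite{Gr} bounded the number of small eigenvalues of a semialgebraic set by its degree, and Li and Tian \cite{LT} bounded the heat kernel of a projective variety. A uniform Poincar\'e inequality for functions vanishing on the boundary is in \cite{VV}, and eigenvalues of functions under degeneration are studied in \cite{Yo,Ca}. For forms on projective varieties, Grieser and Lesch \cite{GL} proved discreteness of the spectrum for isolated singularities outside the three middle degrees, and Bei \cite{Be} treated the canonical bundle and surfaces. We know of no earlier bound by the degree for forms in general.

The main difficulty is that there is no retraction to work with. The one in \cite{Sh} loses a Jacobian factor, which only a large $p$ absorbs, and it lives on a neighborhood whose size is not uniform in families. We view a closed form as a cycle instead, and deform it, with bounded norm, to the mean of a \emph{definable} family of cycles of bounded complexity (Theorem \ref{deform}). This is in the spirit of the Federer--Fleming deformation theorem \cite{FF}, with complexity in place of mesh size. O-minimality then shows that boundedly many such means generate all the others. The deformation is built by induction on dimension. Its geometric input comes from Valette's regular vector theorem \cite{V1,V2} and the standard lifts used in \cite{Sh}.

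\subsection{Organization of the article}
Section \ref{s3} derives Theorem \ref{C} from a weighted inequality on the sphere. Sections \ref{s4} and \ref{s5} derive Theorems \ref{A} and \ref{B}. Section \ref{s6} states the deformation theorem and sets up its formalism. Section \ref{s7} contains the material from tame geometry and is independent of the preceding four sections. Section \ref{s8} constructs finite models of the $L^p$ complex. Section \ref{s9} proves the deformation theorem and the weighted inequality.

\section{Notations and basic definitions}\label{s2}

We fix $1<p<\infty$, with conjugate exponent $p'$. Forms are measurable and $d$ is the weak exterior derivative. On $L^2$ we give $d$ its maximal domain, let $d^*$ be its adjoint, and put $\D=d+d^*$ and $\Delta=\D^2$. If $M$ is oriented, the Hodge star carries our spectral results over to the minimal domain.

{\bf Subanalytic} means globally subanalytic. {\bf Definable} means definable in the o-minimal structure $\R_{an,\exp}$ \cite{DMM}. In both structures we use cell decomposition, definable choice, triangulation and Hardt triviality \cite{D1}.

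All our objects depend on an index, which ranges over an arbitrary set and is omitted from the notation. A set is {\bf tame} if, for all values of the index, it is a fiber of one and the same definable set. It is {\bf tame subanalytic} if that set can be taken subanalytic. A map is tame if its graph is. We write $a\lesssim b$ if $a\le Cb$ with $C$ independent of the index, and $a\sim b$ if $a\lesssim b\lesssim a$. The words \emph{fixed}, \emph{boundedly many} and \emph{bi-Lipschitz} also refer to constants independent of the index. Any further datum, such as a point, a radius or a form, can be included in the index. So every statement is automatically uniform in such data.

We use two standard consequences of the uniform bound on numbers of connected components (see \cite{YC}).
\begin{itemize}
\item[(F1)] A tame subset of the unit ball of dimension at most $j$ is covered by $\lesssim r^{-j}$ balls of radius $r\le1$. Its $j$-volume in any ball of radius $r$ is $\lesssim r^j$. Consequently a tame subset of the unit cube of measure $\gtrsim1$ contains a cube of side $\gtrsim1$.
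\item[(F2)] If $f$ is a tame map with $|f|\lesssim1$, defined on a subset of the unit cube or of $\R$, then $\int|Df|\lesssim1$.
\end{itemize}
A tame subset $E\subset(0,\infty)$ is {\bf small} if $\int_Edr/r\lesssim1$. Such a set is a union of boundedly many points and intervals, each with bounded ratio of endpoints.

\section{Uniform $L^p$ inequality on a semialgebraic set}\label{s3}

A {\bf weight} is a positive, continuous, tame subanalytic function. No uniform upper or lower bound is required. The following theorem is proved in Section \ref{s9}.

\begin{thm}\label{W}
Let $w$ be a weight on the sphere $\Sp^n$, and put $\|\omega\|=\|w\omega\|_{L^p}$. In each degree there is a space $F$ of closed $L^p$ forms, with $\dim F\lesssim1$, such that every closed $L^p$ form is $\omega=f+d\xi$ with $f\in F$ and $\|f\|+\|\xi\|\lesssim\|\omega\|$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{C}]
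By stereographic projection we may assume that $M$ is a tame subanalytic submanifold of $\Sp^n$. Its Betti numbers are bounded. Hence the closed $L^p$ forms with a primitive in $L^p_{loc}$ form a closed subspace of bounded codimension. Such a subspace has a complement with a projection of norm $\lesssim1$, and we put this complement into $F$. It remains to treat $\omega=d\alpha$ with $\alpha\in L^p_{loc}$ and $\|\omega\|_{L^p}=1$.

For $\eta,\eps>0$ consider the compact set $K=\{x\in M:d(x,\overline M\setminus M)\ge\eta\}$ and the weight
$$w=\eps^{(m-n)/p}\bigl(1+d(x,K)/\eps\bigr)^{-n-1}.$$
Let $\pi$ be the nearest point retraction of a tubular neighborhood of $M$. Let $\chi$ be a smooth function with compact support in that neighborhood and equal to $1$ near $K$. The form $\tilde\omega=d(\chi\pi^*\alpha)$ is closed on $\Sp^n$, and equals $\pi^*\omega$ near $K$. As $\eps\to0$, the weight tends to zero uniformly outside any neighborhood of $K$. Integration over the normal discs therefore gives $\limsup_{\eps\to0}\|\tilde\omega\|\lesssim1$.

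Apply Theorem \ref{W}, and choose an Auerbach basis of the space it provides. We obtain boundedly many closed forms $f_i^\eps$ of norm at most $1$, independent of $\omega$, such that for small $\eps$
$$\tilde\omega=\sum c_i^\eps f_i^\eps+d\xi^\eps,\qquad |c_i^\eps|+\|\xi^\eps\|\lesssim1 .$$

Let $R_\eps\beta$ be the average of $(g^*\beta)|_M$ over the rotations $g$ within $\eps$ of the identity. This operator commutes with $d$. For fixed $x$, the point $gx$ has density $\lesssim\eps^{-n}$, supported in a ball of radius $\lesssim\eps$. By (F1) it follows that $\|R_\eps\beta\|_{L^p(K)}\lesssim\|\beta\|$. Also $R_\eps\tilde\omega\to\omega$ in $L^p(K)$, since $\pi\circ g$ tends to the identity of $M$ in $C^1$ near $K$.

Choose a sequence $\eps\to0$ along which each $R_\eps f_i^\eps$ has a weak limit $f_i^K$ in $L^p(K)$. For a given $\omega$, a further subsequence gives $\omega=\sum c_if_i^K+d\xi$ in the interior of $K$, with bounded $c_i$ and $\|\xi\|_{L^p(K)}$. Taking weak limits in the same way as $\eta\to0$ proves \eqref{ineq}.
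\end{proof}

\section{Eigenvalues of the Hodge Laplacian}\label{s4}

In this section and the next, $p=2$. We use Weil's double complex, as in \cite[Section 5]{Sh}, but with a fine cover.

\begin{prop}\label{fine}
For $0<r\le1$, the closed $L^2$ $k$-forms on $M$ have a subspace of codimension $\lesssim r^{-m}$ in which every $\omega$ equals $d\xi$ with $\|\xi\|\lesssim r\|\omega\|$.
\end{prop}

\begin{proof}
If $\omega$ is closed, orthogonal to $F$ and in the domain of $d^*$, then \eqref{ineq} gives $\|\omega\|^2=\langle d^*\omega,\xi\rangle\le C\|d^*\omega\|\|\omega\|$. So the spectral subspace of $\Delta$ on closed forms for $[0,C^{-2})$ has bounded dimension. On its orthogonal complement, $d^*\Delta^{-1}$ is a linear right inverse of $d$ of norm at most $C$. For $k=0$ that complement is zero and we are done. Let $k\geq1$.

Cover $M$ by its nonempty intersections $U_i$ with the open cubes of side $2r$ centered on $r\mathbb Z^n$. There are $\lesssim r^{-m}$ nonempty intersections $U_I$ of these sets. After rescaling they form a subanalytic family. So on each $U_I$ there is a linear right inverse $K_I$ of $d$, of norm $\lesssim r$, defined on a subspace of bounded codimension of the closed forms.

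Define \v Cech cochains by $\omega^0=(\omega|_{U_i})$, $\xi^j=(K_I\omega^j_I)$ and $\omega^{j+1}=\check\delta\xi^j$. We require each $\omega_I^j$, $j\le k$, to lie in the domain of $K_I$. This imposes $\lesssim r^{-m}$ linear conditions on $\omega$. Then $\omega^k=0$, $\|\omega^j\|\lesssim r^j\|\omega\|$ and $\|\xi^j\|\lesssim r^{j+1}\|\omega\|$.

Let $(\chi_i)$ be a subordinate partition of unity with $|d\chi_i|\lesssim1/r$, and put $(P\beta)_I=\sum_i\chi_i\beta_{iI}$. Set $\eta^{k-1}=\xi^{k-1}$ and $\eta^j=\xi^j-dP\eta^{j+1}$. By descending induction, $\check\delta\eta^j=0$, $d\eta^j=\omega^j$ and $\|\eta^j\|\lesssim r^{j+1}\|\omega\|$. Thus $\eta^0$ is the required primitive.
\end{proof}

\begin{proof}[Proof of \eqref{count}]
On the subspace of Proposition \ref{fine} we have $\|\omega\|\lesssim r\|d^*\omega\|$ whenever $d^*\omega$ is defined. So, for a fixed $c>0$, the spectral subspace of closed forms for $[0,cr^{-2}]$ has dimension $\lesssim r^{-m}$. On the orthogonal complement of the closed $k$-forms, $\Delta_k$ is unitarily equivalent to $\Delta_{k+1}$ on the closure of the range of $d$.
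\end{proof}

\section{Weyl's law}\label{s5}

Write $\lambda=r^{-2}$. By \eqref{count} we may assume $r<1$. Let $e(x)$ be the pointwise trace of the kernel of the spectral projection of $\Delta_k$ for $[0,\lambda]$, so that $N_k(\lambda)=\int_Me$. The next lemma needs the uniformity of \eqref{count} even when $M$ is fixed.

\begin{lem}\label{trace}
For every ball $B\subset\R^n$ of radius $r$ we have $\int_{M\cap B}e\lesssim1$.
\end{lem}

\begin{proof}
Choose smooth $0\le\chi_j\le1$, $0\le j\le2m+2$, with compact support in $2B$ and $|d\chi_j|\lesssim1/r$, such that $\chi_0=1$ on $B$ and $\chi_{j+1}=1$ on the support of $\chi_j$. Let $\D'$ be the operator $d+d^*$ of $M\cap2B$. By \eqref{count} for the rescaled manifolds $M\cap 2B$, the operator $(r\D'+i)^{-1}$ is bounded in the Schatten class of order $m+1$.

Multiplication by $\chi_j$ maps the domain of $\D$ into that of $\D'$, and $r[\D,\chi_j]$ is bounded. So $A_j=\chi_j(r\D+i)^{-1}$ is bounded in the same Schatten class. If $E$ is the spectral projection of $r\D$ for $[-1,1]$, then
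$$\chi_jE=A_j(r\D+i)\chi_{j+1}E=A_j\Bigl(\chi_{j+1}(\chi_{j+2}E)(r\D+i)E+r[\D,\chi_{j+1}](\chi_{j+2}E)\Bigr).$$
Iterate this $m+1$ times. H\"older's inequality for Schatten norms then bounds the trace norm of $\chi_0E$.
\end{proof}

We also use the interior Weyl law. Fix a large integer $L=L(m)$. Say that $M$ is {\bf regular at $x$ at scale $s$} if a neighborhood of $x$ is parametrized by a ball of radius $s$ centered at $x$, in which the metric $g$ is comparable to the Euclidean one and $|\pa^\alpha g|\lesssim s^{-|\alpha|}$ for $|\alpha|\le L$. In that case
\begin{equation}\label{local}
|e(x)-c_{m,k}r^{-m}|\lesssim r^{1-m}/s\qquad(r\le s).
\end{equation}
After scaling to $s=1$, this is the classical estimate obtained from Hadamard's parametrix and the Fourier Tauberian theorem \cite[Sections 17.4--17.5]{Ho}. That argument applies to operators of Laplace type on bundles, and by finite propagation speed it uses only the coefficients in the chart.

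\begin{proof}[Proof of \eqref{weyl}]
Outside a set of lower dimension, $M$ is a disjoint union of boundedly many graphs of smooth tame subanalytic maps $f$ with $|Df|\lesssim1$, over open subsets $U$ of coordinate $m$-planes. Apply Lemma \ref{doubling} below to the successive derivatives of $f$. We get a tame nowhere dense set $W\supset\pa U$ such that $M$ is regular at $x=(y,f(y))$ at the scale $s(x)=\min(1,d(y,W)/2)$.

The set $\{s\le r\}$ lies within $\lesssim r$ of a tame set of dimension less than $m$. By (F1) it is covered by $\lesssim r^{1-m}$ balls of radius $r$ and has volume $\lesssim r$. Lemma \ref{trace} and \eqref{local} give
\begin{equation}\label{remainder}
|N_k(\lambda)-c_{m,k}\Vol(M)r^{-m}|\lesssim r^{1-m}\Bigl(1+\int_{\{s>r\}}\frac1s\Bigr).
\end{equation}
Since $\Vol\{s\le t\}\lesssim t$ for all $t$, the integral is $\lesssim\log(2/r)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
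Projective space embeds isometrically and algebraically in the space of Hermitian matrices. So the above applies, after a fixed dilation. It suffices to find a second regularity scale $s'$ with $\int_M1/s'\lesssim1$, since $\max(s,s')$ can then be used in the integrand of \eqref{remainder}.

Given $x\in M$, take a standard affine chart in which its coordinates have modulus at most $1$. Near $x$, the variety is the graph of a holomorphic map $f$ over a coordinate plane $\mathbb C^{m/2}$. Choosing the largest Pl\"ucker coordinate of $T_xM$, we have $|\pa_if_j|\le1$ at the projection $y$ of $x$.

For each chart and each plane, choose a complex hypersurface $H$ of bounded degree in the plane with two properties. First, over the complement of $H$, the components that dominate the plane form an unramified finite covering contained in $M$. Second, on that covering each nonconstant $\pa_if_j$ omits the values $2$ and $3$.

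Schottky's theorem, applied on complex lines through $y$, bounds $Df$ on the ball of radius $\frac12\min(1,d(y,H))$. By Cauchy's estimates $s'=\frac14\min(1,d(y,H))$ is a regularity scale. Since $H$ has real codimension $2$, (F1) gives $\Vol\{s'\le t\}\lesssim t^2$. Hence $\int_M1/s'\lesssim1$.
\end{proof}

\section{Introduction to the deformation theorem}\label{s6}

\begin{ex}
On the plane annulus $\eps<|x|<1$, consider the closed forms $dg(|x|)$ with $g(1)-g(\eps)=1$. The one of least $L^2$ norm is $d\log|x|/\log(1/\eps)$. As a current, it is the mean of the circles $|x|=\eps^v$ over $0<v<1$. This is why we average cycles, and why we allow the exponential function although the geometry is semialgebraic.
\end{ex}

Let $\Omega$ be an open subset of $\R^n$ or a round sphere, with a weight $w$. A {\bf $k$-current} will mean an $L^p$ form $T$ of degree $\dim\Omega-k$, with norm $\|T\|=\|wT\|_{L^p}$. We regard it as a current of dimension $k$, with signs normalized so that $\pa=d$.

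A definable chain is a finite real combination of bounded oriented definable $C^1$ manifolds of one dimension, regarded as a current. Its boundary is again a definable chain and is computed simplicially in any adapted triangulation; Stokes' formula follows from $C^1$ triangulation \cite{CP}. The chain is tame if it involves boundedly many tame manifolds. Its coefficients are unrestricted.

\begin{df}
Let $k\in\mathbb Z$ and $Q=(0,1)^\mu$. A {\bf random $k$-chain} on $\Omega$ is a definable chain $X$ of dimension $k+\mu$ in the open manifold $\Omega\times Q$. We identify $X$ with $X\times(0,1)$, so that $\mu$ can always be increased. Its {\bf support} is the closure of its image under the projection $\pi$ to $\Omega$. Its {\bf mean} is the current
$$\bar X(\varphi)=X(\varphi\wedge dv_1\wedge\dots\wedge dv_\mu).$$
For a positive function $\rho$ on $\Omega$, let $|X|_\rho$ be $\rho^{-\mu}$ times the mass measure of $X$ in the metric $dx^2+\rho^2dv^2$. Let $\|X\|_\rho$ be the weighted $L^p$ norm of the density of $\pi_*|X|_\rho$, or $\infty$ if there is no density. We write $\|fX\|_\rho$ for the same norm with $w$ replaced by $fw$.
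\end{df}

Taking the mean commutes with $\pa$. Write the tangent multivector of $X$ as $\sum\xi_j$, where $\xi_j$ has $\mu-j$ factors along $Q$. Then $|X|_\rho$ has density $(\sum\rho^{-2j}|\xi_j|^2)^{1/2}$. Hence $\|X\|_\rho$ is nonincreasing in $\rho$, and $\|\bar X\|\lesssim\|X\|_\rho$. Tame bi-Lipschitz maps of $\Omega$ preserve all these notions up to bounded factors.

\begin{df}
A {\bf pair} of dimension $k$ consists of a $k$-current $T$ and a tame random $(k-1)$-chain $Y$ of finite norm, with $\pa Y=0$ and $\pa T=\bar Y$. A {\bf resolution} of the pair consists of a tame random $k$-chain $X$ and a $(k+1)$-current $S$ with
$$\pa X=Y,\qquad T=\bar X+\pa S.$$
The pair is {\bf bounded at scale $r$} if $\|T\|+r\|Y\|_r\lesssim1$. The resolution is bounded at scale $r$ if $\|X\|_r+\|S\|/r\lesssim1$.
\end{df}

A dilation, together with multiplication of $w$ by a constant, turns scale $r$ into scale $1$.

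\begin{thm}[Deformation theorem]\label{deform}
For every weight on $\R^n$, every pair that is bounded at scale $1$ and supported in the closed unit ball has a resolution that is bounded at scale $1$ and supported in the ball of radius $2$.
\end{thm}

We denote this statement by $(H_n)$. The case of real interest is $Y=0$. General pairs are needed for the induction.

\subsection{Three operations}
The first is {\bf cutting}. For a tame Lipschitz function $\chi:\Omega\to[0,1]$, let $\chi*X$ be the part of $X\times(0,1)$ where the new coordinate is less than $\chi(x)$. Its mean is $\chi\bar X$, and
$$\pa(\chi*X)=\chi*\pa X+\Gamma_\chi X,$$
where $\pm\Gamma_\chi X$ is the lift of $X$ to the graph of $\chi$ over $\{0<\chi<1\}$. Therefore
\begin{equation}\label{cut}
\|\chi*X\|_\rho\le\|1_{\{\chi>0\}}X\|_\rho,\qquad
\|\Gamma_\chi X\|_\rho\lesssim\bigl\|(|\nabla\chi|+\rho^{-1})1_{\{0<\chi<1\}}X\bigr\|_\rho .
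\end{equation}
For currents put $\Gamma_\chi T=\pa(\chi T)-\chi\pa T=d\chi\wedge T$. Then $\Gamma_\chi$ commutes with means and anticommutes with $\pa$.

\begin{lem}[Zooming]\label{zoom}
Let $Y$ be a tame random cycle with compact support, and let $Q'\subset Q$ be a cube of side $\gtrsim1$. Let $Y'$ be obtained by restricting $Y$ to $Q'$ and dilating $Q'$ onto $Q$. Then $Y-Y'=\pa H$, where $H$ is tame, is supported in the support of $Y$, and satisfies $\|H\|_r\lesssim r\|Y\|_r$ for every $r>0$. Moreover:
\begin{itemize}
\item[(i)] If $Y$ has negative dimension, $Q'$ can be chosen so that $Y'=0$.
\item[(ii)] Let $Y$ be supported in the unit ball of $\R^n$. Let $\rho=\eps+d(\cdot,Z)$, where $0<\eps\le1$ and $Z\ni0$ has boundedly many points. Then $Q'$ can be chosen so that $\|\rho Y'\|_\rho\lesssim\|Y\|_1$.
\end{itemize}
\end{lem}

\begin{proof}
Extend the dilation to a map of $\overline Q$ to itself by truncating each coordinate. The linear homotopy between this map and the identity preserves $\pa Q$, and it gives $H$. In case (i) the projection of $Y$ to $Q$ is nowhere dense, so (F1) applies.

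For (ii), call a regular point $(x,v)$ of $Y$ good if its tangent space contains the graph of a linear map $L_1+L_2:\R^\mu\to\R^n$ with
$$\operatorname{rank}L_1\le1,\qquad |L_1|\le\Lambda,\qquad |L_2|\le\Lambda\rho(x).$$
Let $E$ be the set of $v$ over which some regular point is not good, and select such a point $x(v)$ definably. Write $x=z+s\theta$, with $z\in Z$ nearest to $x$, $s\geq0$ and $|\theta|=1$. For almost every $v\in E$, the graph of $Dx=\theta\,ds+sD\theta$ is tangent to $Y$, so $|ds|+|D\theta|>\Lambda$. By (F2) the measure of $E$ is $\lesssim1/\Lambda$.

Fix $\Lambda$ large and take $Q'$ disjoint from $E$. At a good point $|\xi_j|\lesssim\rho^{j-1}|\xi_0|$ for $j\ge1$. This gives the estimate.
\end{proof}

The third operation is {\bf sweeping}. Let $\sigma(u)$, $u\in I\subset\R$, be a tame family of random chains on the unit sphere. In such a family we always require the coefficients to lie in a set of bounded cardinality that is independent of $u$. By Hardt triviality, after boundedly many points are removed from $I$, the $\sigma(u)$ are the slices of a tame chain $\Sigma$ in $I\times\Sp^{n-1}\times Q$, their {\bf sweep}. We orient sweeps so that sweeping commutes with $\pa$ and the form $\bar\Sigma$ restricts to $\bar\sigma(u)$.

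\begin{lem}\label{sweep}
There is a tame function $\nu\ge0$ with $\int\nu\,du\lesssim1$ such that $\Sigma$ and its projection $H$ to $\Sp^{n-1}\times Q$ satisfy
$$|\Sigma|_1\le\int(1+\nu)\,|\sigma(u)|_1\,du,\qquad |H|_1\le\int\nu\,|\sigma(u)|_1\,du .$$
\end{lem}

\begin{proof}
Discarding a set of lower dimension, assume that $\Sigma$ is carried by a $C^1$ manifold on which $u$ is a submersion. At each of its points take the least $|\zeta|$ for which $(1,\zeta)$ is tangent. Let $\nu(u)$ be the supremum of this quantity over the slice at $u$. The two inequalities follow from the area and coarea formulas.

Given $\Lambda>0$, select definably in each nonempty slice a point where the quantity is at least $\min(\nu/2,\Lambda)$. The resulting curve in $\Sp^{n-1}\times Q$ has at least that speed. By (F2) its length is bounded independently of $\Lambda$.
\end{proof}

Let $\Sp_r\subset\R^n$ be the sphere of radius $r$. Apply the lemma, with $u=\log r$, to chains $\sigma(r)$ on $\Sp_r$. The set of radii where $\nu>1$ is small. So over any interval $J$ that avoids a certain small set, the sweep is a random chain on the annulus $\{|x|\in J\}$ with
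\begin{equation}\label{radial}
\|\Sigma\|_r^p\lesssim\int_J\|\sigma(r)\|_r^p\,dr .
\end{equation}
Here and below, on an annulus, $r$ also denotes the function $|x|$.

\subsection{Local resolutions}
In this subsection boundedness refers to a scale $r$. Say that {\bf pairs resolve near $x$} if for every fixed $\eta>0$ there is a fixed $c>0$ such that bounded pairs supported in $B(x,cr)$ have bounded resolutions supported in $B(x,\eta r)$.

\begin{lem}\label{glue}
Let $A$ be a compact set covered by boundedly many balls of radius $r$. Suppose that pairs resolve near every point within $\theta r$ of $A$, for some fixed $\theta>0$. Then, for every fixed $\eta>0$, every bounded pair supported in $A$ has a bounded resolution supported within $\eta r$ of its support.
\end{lem}

\begin{proof}
We use induction on the dimension $k$ of the pair $(T,Y)$, for all $A$ at once. If $k<0$ then $T=0$, and Lemma \ref{zoom}(i) applies.

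Let $k\ge0$, assume $\eta<\theta/2$, and take $c<\eta/3$ corresponding to $\eta/3$. Cover the support by $l\lesssim1$ balls $B(x_i,cr/4)$ centered in it. Take a tame $\chi$ that equals $1$ on $B(x_1,cr/2)$, vanishes outside $B(x_1,3cr/4)$, and has $|\nabla\chi|\lesssim1/r$.

By \eqref{cut}, $r(\Gamma_\chi T,-\Gamma_\chi Y)$ is a bounded pair of dimension $k-1$. By induction it has a bounded resolution $r(X',S')$ within $cr/(8l)$ of its support. Then
$$(\chi T-S',\ \chi*Y+X')$$
is a bounded pair supported in $B(x_1,cr)$, so it can be resolved. Subtract it from $(T,Y)$. The new support lies within $cr/(8l)$ of the part of the old support outside $B(x_1,cr/2)$. Repeat this with $x_2,\dots,x_l$. The supports move by at most $cr/8$ in total, so nothing remains at the end.
\end{proof}

In particular, by using charts, $(H_n)$ implies that on an $n$-sphere of radius $r$ every pair bounded at scale $r$ has a resolution bounded at scale $r$.

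Say that a weight $w$ on $\R^n$ is a {\bf product at $(x,r)$} if there is a tame subanalytic bi-Lipschitz embedding $\phi:[-r,r]^n\to\R^n$ with $\phi(0)=x$ and $w(\phi(z_1,z'))\sim w(\phi(0,z'))$. This property persists when $r$ is decreased or multiplied by a bounded factor.

\begin{lem}\label{product}
Assume $(H_{n-1})$. If $w$ is a product at $(x,r)$, then pairs resolve near $x$.
\end{lem}

\begin{proof}
After applying the chart, a translation and a dilation, the pair is supported in $[0,1]\times B^{n-1}$ and $w$ depends only on $z'$. Let $q(z)=z'$. By H\"older's inequality $q_*(T,Y)$ is a bounded pair in $\R^{n-1}$. Let $(X',S')$ be a bounded resolution of it.

Let $\iota$ be push-forward by $z'\mapsto(u,z')$. Let $h$ be the chain homotopy defined by $z\mapsto((1-\tau)z_1+\tau u,z')$, $0\le\tau\le1$. For random chains $u\in(0,1)$ is a new coordinate of $Q$, and for currents we average over $u$. Both operators commute with means, and $1-\iota q_*=\pa h+h\pa$.

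Both are bounded. For $h$, at a fixed $\tau$, the effect on densities is a dilation of $z_1$ by $1-\tau$ followed by convolution with the uniform measure on $[0,\tau]$. This is bounded on $L^p[0,1]$, by the bound on the dilation if $\tau\le\frac12$ and by the bound on the kernel otherwise. So $(\iota X'+hY,\ \iota S'+hT)$ is a bounded resolution, supported in $[0,1]\times2B^{n-1}$.
\end{proof}

\section{Bi-Lipschitz homeomorphisms and integrals in tame families}\label{s7}

We quote two theorems.

\emph{The preparation theorem} \cite{LR}. For a subanalytic function $g(u,\tau)$, $\tau\in\R$, there is a subanalytic cell decomposition such that, on each cell open in the direction of $\tau$, $|g|\sim a(u)|\tau-\theta(u)|^\alpha$ with $a,\theta$ subanalytic and $\alpha\in\mathbb Q$.

\emph{The regular vector theorem} \cite[Theorem 2.2]{V2}, \cite[Section 3.1]{V5}. For a subanalytic family of nowhere dense sets in $\R^n$, there is a subanalytic family of uniformly bi-Lipschitz homeomorphisms of $\R^n$ carrying them into the union of the graphs of functions $\xi_1\le\dots\le\xi_b$ on $\R^{n-1}$. These functions form subanalytic families and are uniformly Lipschitz.

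\subsection{Uniform trivializations}

\begin{lem}\label{doubling}
For a tame subanalytic $g:\R^n\to\R$ there is a closed nowhere dense tame subanalytic set $W$, outside which $g$ is smooth, such that $|g(x')|\sim|g(x)|$ for $|x'-x|\le d(x,W)/2$, and $|\nabla g|\lesssim|g|/d(\cdot,W)$.
\end{lem}

\begin{proof}
Prepare $g$ and its first derivatives with respect to each coordinate in turn. Let $W$ contain the boundaries of all the cells and the graphs of all the centers $\theta$. Take it large enough that these functions are smooth and of locally constant sign outside $W$. Each of them then varies by a bounded factor along any coordinate segment whose length is at most its distance to $W$. Chains of such segments give the first assertion, for $g$ and for $\pa_ig$. Integrating $\pa_ig$ along a segment gives the second.
\end{proof}

The next lemma is a quantitative form of Valette's bi-Lipschitz triviality \cite{V1}. We prove it by the standard lifts of \cite[Section 6]{Sh}.

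\begin{lem}\label{lift}
Let $g_i(y,z)\ge0$ be boundedly many tame subanalytic functions on $\R^k\times\R^n$. There are boundedly many tame subanalytic functions $a_j(y)\ge0$, and a tame subanalytic family of maps $h_{y,y'}$, with the following property. If $a_j(y)\sim a_j(y')$ for all $j$, then $h_{y,y'}$ is a bi-Lipschitz homeomorphism of $\R^n$ and $g_i(y',h_{y,y'}z)\sim g_i(y,z)$.
\end{lem}

\begin{proof}
For $n=0$ take the $a_j$ to be the $g_i$. Let $n>0$ and write $z=(x,z_n)$, $u=(y,x)$. By the regular vector theorem we may assume that the sets $W$ of Lemma \ref{doubling} for the functions $g_i(y,\cdot)$ lie in the graphs of $\xi_1(u)\le\dots\le\xi_b(u)$, which are uniformly Lipschitz in $x$.

For $\tau>0$ consider the functions
$$\gamma(u,\tau)=g_i\bigl(u,\ \xi_l(u)\pm\min(\tau,\beta(u)/2)\bigr),$$
where $\beta\in[0,\infty]$ is the thickness of the band on the corresponding side of $\xi_l$. By Lemma \ref{doubling}, $\gamma(u,\tau)\sim\gamma(u,\tau')$ when $\tau\sim\tau'$.

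Prepare each $\gamma$ with respect to $\tau$. List the indicator functions of the base cells, and the absolute values of the walls, centers and coefficients. Suppose that all the listed functions are comparable at $u$ and $u'$. Given $\tau$, choose $\tau_1\sim\tau$ that differs by a large fixed factor from the absolute values of all walls and centers at $u$. Then $(u,\tau_1)$ and $(u',\tau_1)$ lie in the same cell, and the prepared form gives $\gamma(u,\tau_1)\sim\gamma(u',\tau_1)$. Hence $\gamma(u,\tau)\sim\gamma(u',\tau')$ whenever $\tau\sim\tau'$.

Add the functions $\xi_{l+1}-\xi_l$ and $g_i(u,\xi_l(u))$ to the list, and apply the inductive hypothesis to it. Lift the resulting map of $\R^{n-1}$ so that it sends graphs to graphs, is affine on the vertical segments between them, and is a translation on the vertical half-lines. The thicknesses of the bands are preserved up to bounded factors. So the lift and its inverse are continuous with bounded derivatives, and the lift is bi-Lipschitz. It preserves the $g_i$ up to bounded factors by the previous paragraph.
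\end{proof}

\begin{prop}\label{isotopy}
For $g_i$ as above there is a closed nowhere dense tame subanalytic $W\subset\R^k$ with the following property. For each $y_0\notin W$ there are $R\gtrsim\min(1,d(y_0,W))$ and a tame subanalytic family $h_y$, $|y-y_0|<R$, of bi-Lipschitz homeomorphisms of $\R^n$ fixing $0$, such that
$$g_i(y,h_yz)\sim g_i(y_0,z),\qquad |h_yz-h_{y'}z|\lesssim|z|\,|y-y'|/R .$$
\end{prop}

\begin{proof}
Add $|z|$ to the $g_i$, so that the maps of Lemma \ref{lift} fix $0$. Let $W_0$ be the union of the sets given by Lemma \ref{doubling} for the $a_j$. On a ball $B=B(y_0,R)$ with $R\le\min(1,d(y_0,W_0))/2$, put $h_y=h_{y_0,y}$.

Let $E$ be the set of $y\in B$ for which there is $z\ne0$ such that $h$ is $C^1$ near $(y,z)$ and $|\pa_yh|>\Lambda|z|/R$ there. Select such a point $z(y)$ subanalytically, and put $z(y)=0$ outside $E$. By Lemma \ref{doubling} and (F1) there is a ball $B'\subset B$ of radius $\gtrsim R$ on which $z(y)$ and $h_yz(y)$ have derivatives $\lesssim|z(y)|/R$. These constants do not depend on $\Lambda$. By the chain rule $B'$ misses $E$ once $\Lambda$ is a large fixed constant.

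A definable family of continuous maps is jointly continuous outside a nowhere dense set of parameters \cite[Chapter 6]{D1}. So we may also take $h$ continuous on $B'\times\R^n$. The conclusion then holds at the center $y_1$ of $B'$, for the family $h_yh_{y_1}^{-1}$ and a radius $\gtrsim R$.

Fix the subanalytic family of maps and the constants obtained in this way. Let $\tau(y)\in[0,1]$ be the supremum of the radii for which some member of that family satisfies the conclusion at $y$ with those constants. This function is tame subanalytic. Let $W\supset W_0$ satisfy Lemma \ref{doubling} for $\tau$. Taking $R=\min(1,d(y_0,W))/2$ above gives $\tau(y_0)\sim\tau(y_1)\gtrsim R$.
\end{proof}

Part (a) of the next corollary is close in spirit to the stratifications of Mostowski \cite{Mo} and Halupczok \cite{Ha}.

\begin{cor}\label{geometry}
Let $w$ be a weight on $\R^n$, $n\ge1$.
\begin{itemize}
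\item[(a)] There is a set $Z$ of boundedly many points such that $w$ is a product at $(x,\min(1,d(x,Z)))$ for all $x\notin Z$.
\item[(b)] There is a fixed $\kappa>1$ with the following property. For $r\le1$ outside a small set, there is a bi-Lipschitz homeomorphism from $[r,\kappa r]\times\Sp_r$ onto $\{r\le|x|\le\kappa r\}$, taking $\{s\}\times\Sp_r$ to $\Sp_s$, under which $w$ is comparable to a function independent of $s$.
\end{itemize}
\end{cor}

\begin{proof}
(a) Call $\Phi(\R^k\times0)$ a $k$-sheet if $\Phi$ is a tame subanalytic bi-Lipschitz homeomorphism of $\R^n$. We find unions $Z_k$ of boundedly many $k$-sheets with the stated property, starting from $Z_n=\R^n$.

Given $Z_k$ with $k\ge1$, apply Proposition \ref{isotopy} to $w\circ\Phi$ for each of its sheets. By the regular vector theorem, the sets $\Phi(W\times0)$ lie in a union $Z_{k-1}$ of boundedly many $(k-1)$-sheets. Put $r(x)=\min(1,d(x,Z_{k-1}))$. The charts $(y,z)\mapsto\Phi(y,h_yz)$, $|z|\le R$, show that $w$ is a product at $(x,r(x))$ whenever $d(x,Z_k)\le cr(x)$, for a small fixed $c$. At the other points this follows from the property of $Z_k$. Take $Z=Z_0$.

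(b) Apply Proposition \ref{isotopy} with $k=1$ to $g(y,z)=w(yz)1_{\{|z|=1\}}$. The set $W$ is finite, so $d(r,W)\ge r/2$ outside a small set.
\end{proof}

\subsection{Integrals}
Integrals of definable functions need not be definable. We need them only up to a bounded factor, and for this we adapt Rosenlicht's asymptotic integration in Hardy fields \cite{Ros}.

\begin{lem}\label{integral}
Let $g(t,y)>0$ be definable, with $y\in\R$. There is a definable $G$ such that, for each $t$, we have $\pa_yG\sim g$ for all but finitely many $y$, with constants independent of $t$.
\end{lem}

\begin{proof}
We use the compactness theorem. Take $(t,y)$ in an elementary extension of $\R_{an,\exp}$, with $y$ outside the definable closure $R$ of $\R\cup\{t\}$. It suffices to find an $R$-definable $G$ with $v(G'(y))=v(g(t,y))$ and $G'(y)>0$. Here $v$ is the valuation whose ring consists of the elements bounded by real numbers. Finitely many such $G$ then cover all cases, and they can be patched definably.

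Differentiation in $y$ is a derivation of the definable closure of $R\cup\{y\}$. By \cite{DMM}, $g$ is given at $(t,y)$ by a term in the restricted analytic functions, $\exp$ and $\log$. Let $F$ be the closure under subanalytic functions of $R$, $y$ and the values of all subterms. By the chain rule $F'\subset F$. By the Wilkie inequality \cite{D2}, $v(F^\times)/v(R^\times)$ has finite dimension over $\mathbb Q$, at most the number of generators. Call a positive $f\in F$ \emph{new} if $v(f)\notin v(R^\times)$.

We claim that
\begin{equation}\label{slow}
v(b')>v(f'/f)\qquad\text{if $f$ is new and $b\in F$ is bounded.}
\end{equation}
By the exchange property, $b=\beta(\log f)$ for a bounded $R$-definable function $\beta$. For real $\eta>0$, the set $\{|\beta'|>\eta\}$ is a finite union of intervals of bounded length with endpoints in $R$. The element $\log f$ is not at bounded distance from $R$, so it lies outside this set. This proves \eqref{slow}.

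Suppose that $f_1,\dots,f_l$ are new and the values $v(f_i'/f_i)$ are distinct. Then the $v(f_i)$ are independent modulo $v(R^\times)$. Indeed, a nontrivial relation $\prod f_i^{q_i}=ab$, with $a\in R$ and $v(b)=0$, would give $v(b')=v(f_i'/f_i)$ for some $i$, contrary to \eqref{slow}. So $v(f'/f)$ takes finitely many values on new elements.

If there is no new element, take $G=ay$, where $0<a\in R$ and $v(a)=v(g)$. Otherwise choose a new $f$ with $v(f'/f)$ maximal, and put $h=g/|f'/f|$. If $v(h)=v(a)$ for some $a\in R$, take $G=\pm a\log f$. If $h$ is new, then $b=(f'/f)/(h'/h)$ is bounded and $(hb)'=h(f'/f+b')$. By \eqref{slow} we can take $G=\pm hb$.
\end{proof}

Integrating one variable at a time, we see that the integral of a nonnegative definable function over the members of a definable family of manifolds is comparable to a definable function of the parameters, with values in $[0,\infty]$. The density of $\pi_*|X|_r$ is such an integral by the coarea formula. Its existence is a definable condition on the rank of $\pi$. Hence:

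\begin{cor}\label{norms}
In a tame family of random chains, $\|X\|_r$ is comparable to a tame function of $r$ and the parameters.
\end{cor}

\section{Finite models}\label{s8}

In this section we assume $(H_{n-1})$, and $w$ is a weight on $\R^n\setminus\{0\}$. We replace the $L^p$ complexes of the spheres $\Sp_r$ by finite complexes whose differential does not depend on $r$.

\begin{df}
A {\bf model} over an interval $I\subset(0,1]$ consists of the following data:
\begin{itemize}
\item a chain complex $(\C,\delta)$ with a homogeneous basis of boundedly many elements $e$;
\item tame positive functions $a_e$ on $I$, defining norms $|c|_r=\sum|c_e|a_e(r)$;
\item tame families $\sigma_e(r)$ of random chains on $\Sp_r$, extended linearly to $\C$, such that
$$\pa\sigma_c=\sigma_{\delta c},\qquad \|\sigma_c(r)\|_r+r|\delta c|_r\lesssim|c|_r .$$
\end{itemize}
The model is {\bf exact in dimension $j$} if the following holds for all $r\in I$. Let $y\in\C_{j-1}$ with $\delta y=0$, and let $T$ be a $j$-current on $\Sp_r$ with $\pa T=\bar\sigma_y(r)$. Then there are $c\in\C_j$ and a current $S$ with
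$$\delta c=y,\qquad T=\bar\sigma_c(r)+\pa S,\qquad |c|_r+\|S\|/r\lesssim\|T\|+r|y|_r .$$
\end{df}

\begin{lem}\label{circuit}
Let $\sigma_1,\dots,\sigma_l$ be boundedly many tame random chains on a sphere, with coefficients in a set $\Lambda$ of bounded cardinality. Let $V\subset\R^l$ be a subspace. Suppose that $X$ is tame and
$$y\in V,\qquad \pa X=\sum y_i\sigma_i .$$
Then $(y,X)$ is a sum of boundedly many tame solutions $(y',X')$ of these equations, with $|y_i'|\le|y_i|$ and $|X'|_r\le|X|_r$. Each of them is a multiple of a solution with coefficients in a set $\Lambda'$ of bounded cardinality. The set $\Lambda'$ depends only on $\Lambda$, $V$ and the definable families involved.
\end{lem}

\begin{proof}
In an adapted tame triangulation, the equations form a linear system whose matrix belongs to a bounded list. A vector in a subspace of $\R^N$ is a sum of at most $N$ vectors of that subspace which have minimal support and are dominated by it coordinatewise \cite{Roc}. Up to scalars, a subspace has at most $2^N$ vectors of minimal support.
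\end{proof}

\begin{prop}\label{model}
The interval $(0,1]$ is a union of boundedly many intervals and points, over each of which there is a model that is exact in all dimensions $j\le n$.
\end{prop}

\begin{proof}
Start with $\C=0$, which is exact in negative dimensions. Suppose that we have a model that is exact below $j$ and has generators only below $j$. We add generators of dimension $j$, which does not affect exactness below $j$.

Let $(T,y)$ be as in the definition, with $\|T\|+r|y|_r=1$. The pair $(T,\sigma_y(r))$ on $\Sp_r$ has a resolution $(X,S)$ bounded at scale $r$. So we may replace $T$ by $\bar X$. By Lemma \ref{circuit} it suffices to treat the nonzero solutions of
$$\delta y=0,\qquad\pa X=\sigma_y(r)$$
that have finite norm, belong to one tame family, and have coefficients in one set of bounded cardinality independent of $r$. Parametrize these solutions by a tame set of points $(r,\theta)$. By Corollary \ref{norms} there is a tame function
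$$\ell(r,\theta)\sim\|X\|_r+r|y|_r .$$

Decompose the graph of $\ell$ into cells, with the coordinates ordered as $(r,\ell,\theta)$. We may assume that on each cell $y$ is constant and the family $X$ is Hardt trivial with constant coefficients. Fix a cell and a value of $r$. Because $\ell$ is the next coordinate, any two points $\theta_0,\theta_1$ of this fiber are joined in it by a tame path along which $\ell\le\max(\ell_0,\ell_1)$.

Apply Lemma \ref{sweep} along this path. The boundary $\sigma_y(r)$ does not move, so the projection of its sweep vanishes. We get a random chain $H$ with
\begin{equation}\label{path}
X_0-X_1=\pa H,\qquad\|H\|_r\lesssim r\max(\ell_0,\ell_1).
\end{equation}

Subdivide the range of $r$ so that, over each piece, each cell is empty, or has $\inf\ell>0$ on every fiber, or has $\inf\ell=0$ on every fiber.

For a cell with $\inf\ell>0$, select $\theta(r)$ definably with $\ell\le2\inf\ell$. Add a generator $e$ with $\delta e=y$, $\sigma_e(r)=X_{\theta(r)}$ and $a_e(r)=\ell(r,\theta(r))$. By \eqref{path}, $c=e$ works for every member of the cell.

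For a cell with $\inf\ell=0$ we must have $y=0$. Let $\ell_1\to0$ in \eqref{path} and take a weak limit of the currents $\bar H$. This gives $\bar X_0=\pa S$ with $\|S\|\lesssim r\ell_0$, so $c=0$ works.
\end{proof}

From now on $w$ is a weight on $\R^n$. Let $\Sigma_c$ be the sweep of $\sigma_c(r)$ and put $\omega_c=\bar\Sigma_c$, so that $\pa\omega_c=\omega_{\delta c}$. We remove a small set of radii so that \eqref{radial} holds for each $\Sigma_e$ and Corollary \ref{geometry}(b) applies.

A {\bf window} is a closed subinterval of one of the remaining intervals, with ratio of endpoints at most $\kappa$. Over a window we identify the spheres by Corollary \ref{geometry}(b). Let $T$ be a closed current over a window, and let $K_sT$ be its integral along the interval factor starting at $s$. For almost every $s$ we have the usual formula
\begin{equation}\label{cartan}
T=\mathrm{pr}^*(T|_s)+\pa K_sT,\qquad\|K_sT\|\lesssim s\|T\|,
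\end{equation}
where $T|_s$ is the restriction of the form $T$ to $\Sp_s$.

\begin{lem}\label{normal}
After a further small set is removed, the models can be chosen with two more properties.
\begin{itemize}
\item[(i)] The basis consists of couples $f,e$ with $\delta f=e$, and of single elements $e$ with $\delta e=0$.
\item[(ii)] Each $a_e$ is continuous and monotone, and varies by a bounded factor on each window.
\end{itemize}
\end{lem}

\begin{proof}
Part (i) is Barannikov's normal form \cite{Ba} with control of norms. Among the nonzero entries of $\delta$, choose one that maximizes $|\delta_{ef}|a_e/a_f$. After subdividing, the choice is independent of $r$. Replace $e$ by $\delta f$, and replace every other basis element $f'$ of the dimension of $f$ by $f'-(\delta_{ef'}/\delta_{ef})f$. Give each new vector its norm as weight. By maximality the new norm is equivalent to the old. The couple $f,\delta f$ splits off as a direct summand, and we continue with the rest. Single elements of dimension $n$ have $\sigma_e=0$, and we delete them.

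Fix a large constant $L$. Subdivide so that the $a_e$ are continuous and monotone, and each couple is either \emph{short} ($a_f\le Lra_e$) throughout or \emph{long} ($a_f>Lra_e$) throughout. Let $s,s'$ be generic points of a window.

Let $e$ be a single element or the lower element of a long couple, and suppose $a_e(s')\le a_e(s)$. Integration from $s$ to $s'$ gives
$$\omega_e|_{s'}-\omega_e|_s=\pa H,\qquad\|H\|\lesssim sa_e(s).$$
Exactness at $s$ gives $\omega_e|_{s'}=\omega_c|_s+\pa S$, with $\delta c=0$ and $|c|_s+\|S\|/s\lesssim a_e(s')$. Thus $\omega_{e-c}|_s=\pa(S-H)$. Exactness in the next dimension gives $e-c=\delta b$ with $|b|_s\lesssim sa_e(s)$. The $e$-coordinate of $\delta b$ is zero if $e$ is single, and is $\lesssim1/L$ otherwise. So $|c_e|\ge\frac12$ for large $L$, and $a_e(s)\lesssim a_e(s')$.

For the upper element $f$ of a long couple we have $\pa(\omega_f|_{s'}-H)=\omega_e|_s$, now for any generic $s,s'$ in the window. Exactness gives
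$$a_f(s)\lesssim a_f(s')+sa_e(s)\le a_f(s')+a_f(s)/L.$$
Hence $a_f(s)\lesssim a_f(s')$ for large $L$.

Finally delete the short couples. Exactness persists. Indeed, if $y$ has no component in them, then the component $c''$ of $c$ in them is a cycle. So $c''=\delta b$ with $|b|_r\lesssim r|c''|_r$, and $\bar\sigma_b$ can be added to $S$.
\end{proof}

\begin{lem}\label{window}
Let $J\ni r$ be a window of length $\gtrsim r$. Let $T$ be a current of dimension at most $n+1$ on the annulus over $J$, with $\pa T=\omega_y$ and $\delta y=0$. Then $T=\omega_c+\pa S$, with $\delta c=y$ and
$$r^{1/p}|c|_r+\|S\|/r\lesssim\|T\|+r^{1+1/p}|y|_r .$$
\end{lem}

\begin{proof}
Choose a generic $s\in J$ with $r^{1/p}\|T|_s\|\lesssim\|T\|$. Exactness gives $T|_s=\omega_c|_s+\pa S_0$. By \eqref{radial} and Lemma \ref{normal}(ii), $\|\omega_c\|\lesssim r^{1/p}|c|_s$ on the annulus. Apply \eqref{cartan} to $T-\omega_c$, and take $S=\mathrm{pr}^*S_0+K_s(T-\omega_c)$.
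\end{proof}

\section{Proof of the deformation theorem}\label{s9}

The essential case is an annulus with an unbounded ratio of radii. The models reduce it to the following statement about functions of one variable.

\begin{lem}\label{line}
Let $A>0$ be tame, continuous and monotone on $[\alpha,\beta]\subset(0,1]$, and let $B\ge0$ be continuous. Let $g$ be Lipschitz with $\|Ag'\|_p+\|Bg\|_p\lesssim1$. Then there is a function $\tilde g=\gamma_1\chi_1+\gamma_2\chi_2$, equal to $g$ at $\alpha$ and $\beta$, such that
$$|\gamma_i|\bigl(\|A\chi_i'\|_p+\|B1_{\{\chi_i>0\}}\|_p\bigr)\lesssim1,\qquad\|A(g-\tilde g)\|_p\lesssim1 .$$
Here $\gamma_i\in\R$, and the $\chi_i$ are tame Lipschitz functions with values in $[0,1]$, with $|\chi_i'|\gtrsim1$ almost everywhere on $\{0<\chi_i<1\}$.
\end{lem}

\begin{proof}
Put $\gamma_1=g(\alpha)$. If $|g|\ge|\gamma_1|/2$ everywhere, take $\chi_1=1$. Otherwise let $c$ be the first point where $|g|=|\gamma_1|/2$, and put $I=\int_\alpha^cA^{-p'}$. H\"older's inequality gives $|\gamma_1|\lesssim I^{1/p'}$.

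The subinterval of $[\alpha,c]$ where $A^{-p'}\ge I/2$ carries at least half of the integral $I$. By Lemma \ref{integral} there is a tame $\chi_1$ that decreases from $1$ to $0$ on this subinterval, with $|\chi_1'|\sim A^{-p'}/I$ there, and is constant on either side. Then $\|A\chi_1'\|_p\lesssim I^{-1/p'}$. Also $|\gamma_1|\le2|g|$ wherever $\chi_1>0$. This gives the first estimate for $i=1$.

Apply the same construction, starting from $\beta$, to $g-\gamma_1\chi_1$. This function vanishes at $\alpha$, so $\gamma_2\chi_2$ does too. Thus $u=g-\tilde g$ vanishes at both ends. Integrating $u'$ from the end where $A$ is larger gives $A|u|\le\int A|u'|\lesssim1$.
\end{proof}

\begin{prop}\label{neck}
Assume $(H_{n-1})$, and let $(T,Y)$ be a pair in $\R^n$ of dimension $k\le n$. There is a small set $E$ with the following property. Let $[a,b]\subset(0,1]\setminus E$ with $b\ge10a$, and suppose that $\|T\|+\|rY\|_r\lesssim1$ on the annulus $a<r<b$. Then the pair has a resolution on this annulus with
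$$\|X\|_1+\|S\|\lesssim1 .$$
On the two ends $a<r<2a$ and $b/2<r<b$ it also satisfies $\|X\|_r+\|S/r\|\lesssim1$.
\end{prop}

\begin{proof}
\emph{Step 1: reduction to $Y=0$.} Outside boundedly many radii, $Y$ is the sweep of its slices $Y_r$. For almost every $r$, $(T|_r,Y_r)$ is a pair on $\Sp_r$. Resolving it gives a tame $X$ with $\pa X=Y_r$ and
$$\|X\|_r\lesssim\|T|_r\|+r\|Y_r\|_r .$$
Apply Lemma \ref{circuit} with $l=1$ and $y=1$. Some summand has $|y'|\gtrsim1$, and we replace $X$ by $X'/y'$. Its coefficients now lie in a set of bounded cardinality independent of $r$.

By Corollary \ref{norms} we can select such a chain $X(r)$ definably, with norm at most a fixed multiple of $\inf\|X\|_r+r\|Y_r\|_r$. We take $X(r)=0$ if $Y_r=0$. Let $X^0$ be the sweep of this family. Let $E$ consist of the small set excluded for $X^0$ in \eqref{radial}, the exceptional radii just met, and the radii removed in Section \ref{s8}.

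On the annulus $\pa X^0=Y$. By \eqref{radial} and the coarea formula, $\|X^0\|_r\lesssim1$. Subtracting $(\bar X^0,Y)$, we may assume that $Y=0$ and $\pa T=0$.

\emph{Step 2: reduction to functions of $r$.} Cover $[a,b]$ by a chain of windows $J_i\ni r_i$ contained in it. We arrange that only consecutive windows meet, and that their intersections have length $\gtrsim r_i$. Let $t_i$ be the norm of $T$ over $J_i\cup J_{i+1}$, so that $\sum t_i^p\lesssim1$.

Lemma \ref{window} gives $T=\omega_{c_i}+\pa S_i$ over $J_i$, with $\delta c_i=0$. Over $J_i\cap J_{i+1}$ we have $\pa(S_i-S_{i+1})=\omega_{c_{i+1}-c_i}$. A second application of the lemma gives
$$S_i-S_{i+1}=\omega_{b_i}+\pa R_i,\qquad\delta b_i=c_{i+1}-c_i .$$
The estimates are
$$r_i^{1/p}\bigl(|c_i|_{r_i}+|c_{i+1}|_{r_i}+|b_i|_{r_i}/r_i\bigr)+\|S_i\|/r_i+\|R_i\|/r_i^2\lesssim t_i .$$

Let $\psi_i(r)$ increase from $0$ to $1$ across $J_i\cap J_{i+1}$, with $|\psi_i'|\lesssim1/r_i$. Define $S^0=S_i-\psi_i\omega_{b_i}-\pa(\psi_iR_i)$ over this intersection, and $S^0=S_i$ over the part of $J_i$ that meets no other window. Put $g=\sum\psi_ib_i$, a function with values in $\C_k$, and put $c=c_1$. Then
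\begin{equation}\label{reduced}
T=\omega_c+\sum_f\pa(g_f\omega_f)+\pa S^0,
\end{equation}
where $f$ runs over the basis of $\C_k$, and
$$\|S^0/r\|\lesssim1,\qquad\int_a^b\bigl(|g'|_r^p+|c+\delta g|_r^p\bigr)dr\lesssim1 .$$

By Lemma \ref{normal}(i), after adding a constant to $g$ we may assume that $c$ is a combination of single elements. The last estimate then splits into its coordinates. It gives $\|\Sigma_c\|_r\lesssim1$ and, for each $f$,
$$\|Ag_f'\|_p+\|Bg_f\|_p\lesssim1,\qquad\text{where }A=a_f,\quad B=|\delta f|_r\lesssim A/r .$$

\emph{Step 3: the resolution.} Apply Lemma \ref{line} to $g_f$ on $[2a,b/2]$. Extend the functions $\chi_{f,i}$, and with them $\tilde g_f=\sum_i\gamma_{f,i}\chi_{f,i}$, by constants over the two ends. On each end $A$ varies by a bounded factor, so $\|A(g_f-\tilde g_f)/r\|_p\lesssim1$ there. Since $B\lesssim A/r$, we also get $\|B\tilde g_f\|_p\lesssim1$ on the ends. Put
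$$X=\Sigma_c+\sum_{f,i}\gamma_{f,i}\,\pa(\chi_{f,i}*\Sigma_f),\qquad S=S^0+\sum_f(g_f-\tilde g_f)\omega_f .$$
Then $X$ is a tame random cycle, and $T=\bar X+\pa S$ by \eqref{reduced}. The estimates for $S$ follow from those for $g_f-\tilde g_f$.

Over $[2a,b/2]$ write $\pa(\chi*\Sigma_f)=\chi*\Sigma_{\delta f}+\Gamma_\chi\Sigma_f$ and use \eqref{cut} with $\rho=1$. The term $\rho^{-1}$ is dominated by $|\chi'|$ on $\{0<\chi<1\}$. So Lemma \ref{line} and \eqref{radial} give $\|X\|_1\lesssim1$ there. On the ends each $\chi_{f,i}$ equals $0$ or $1$. Hence $X=\Sigma_c+\sum\tilde g_f\Sigma_{\delta f}$ there, and $\|X\|_r\lesssim1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{deform}]
Let $(T,Y)$ have dimension $k$. Suppose first that $k>n$. Then $T=0$, and $Y$ is zero or a cycle of top dimension in $\R^n\times Q$. Such a cycle has a constant coefficient, which vanishes since $\bar Y=0$. So assume $k\le n$.

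If $n=0$, Lemma \ref{zoom}(i) reduces the problem to $Y=0$, and $T$ is itself a chain. Let $n\ge1$ and assume $(H_{n-1})$.

Take $Z$ from Corollary \ref{geometry}(a), and add the origin to it. By continuity choose $\eps\in(0,1)$ such that $w$ varies by a factor at most $2$ on $x+[-2\eps,2\eps]^n$ whenever $|x|\le2$. No lower bound on $\eps$ is needed. Put $\rho=\eps+d(\cdot,Z)$. Then $w$ is a product at $(x,\rho(x))$ for all $|x|\le2$. Replacing $(T,Y)$ by $(T-\bar H,Y')$ as in Lemma \ref{zoom}(ii), we may assume that
\begin{equation}\label{scaled}
\|T\|+\|\rho Y\|_\rho\lesssim1 .
\end{equation}

Let $E$ be the union of the small sets of Proposition \ref{neck}, for all centers $z\in Z$, together with $\eps$, $1$ and the nonzero distances between points of $Z$. Let $E'$ be the closure of the set of numbers within a factor $100$ of an element of $E$. It is still small. Consider the components $(a,b)$ of $(\eps,1)\setminus E'$ with $b\ge10a$. There are boundedly many of them.

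For such a component, every distance between points of $Z$ is at most $a/100$ or at least $100b$. This divides $Z$ into clusters. Choose one point $z$ in each cluster and form the annulus $a<|x-z|<b$. On it $\rho$ differs from $|x-z|$ by at most $a/50$. All these annuli, for all the components, are disjoint. We keep those that meet the closed unit ball.

On each annulus take the resolution $(X,S)$ of Proposition \ref{neck}. Take a tame radial cutoff $\chi$ with compact support in the annulus, equal to $1$ for $2a\le|x-z|\le b/2$, and with $|\nabla\chi|\lesssim1/\rho$. Then $(\chi*X,\chi S)$ is bounded at scale $1$. Subtracting the pair that it resolves leaves
$$\bigl((1-\chi)T-\Gamma_\chi S,\ \ Y-\chi*Y-\Gamma_\chi X\bigr).$$
By \eqref{cut} and the estimates on the ends, this pair still satisfies \eqref{scaled}.

After this has been done for every annulus, the remaining pair vanishes wherever $\rho$ lies in one of the intervals $(3a,b/3)$. The complement of these intervals in $[\eps,3]$ is small. So the remaining pair is a sum of boundedly many pairs with disjoint compact supports, on each of which $\rho\sim r$ for some number $r\lesssim1$.

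Each of these pairs is bounded at its scale $r$, by \eqref{scaled}. Its support lies within $\lesssim r$ of $Z$, so it is covered by boundedly many balls of radius $r$. By Lemmas \ref{product} and \ref{glue} it has a resolution that is bounded at scale $r$, hence at scale $1$, and is supported in the ball of radius $2$. The sum of all the resolutions constructed proves $(H_n)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{W}]
Extend $w$ to $\R^{n+1}\setminus\{0\}$ as $w(x/|x|)$. By $(H_n)$ and Proposition \ref{model} there is an exact model at $r=1$. Take $F=\{\bar\sigma_c(1):\delta c=0\}$ in the relevant dimension, and apply exactness with $y=0$.
\end{proof}

\end{document}
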